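\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}

\title[The Neumann problem for linearized Monge-Amp\`ere equations]
{Harnack inequality and H\"older estimates up to the boundary for the linearized
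Monge-Amp\`ere equation of optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Caffarelli-Guti\'errez Harnack inequality up to the boundary for the
Neumann problem obtained by linearizing optimal transport. The source and the target
are arbitrary bounded convex domains, the densities may vanish at the boundary at a
polynomial rate, and the Harnack constant does not depend on the domains. We deduce
global H\"older estimates in every dimension for right-hand sides containing the
divergence of a bounded vector field. As an application, among measurable densities
bounded above and below on convex supports, the Brenier potential is Lipschitz
continuous in a H\"older norm with respect to the $\infty$-Wasserstein distance.
Both marginals and both supports may vary.
\end{abstract}

\maketitle

\section{Introduction and Statements of the Main Results}

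This paper concerns the boundary behavior of solutions to the Neumann problem
\begin{equation}\label{eqn}
\begin{cases}
-\dv(f\ba Du)=fb-\dv(f\bF)&\text{in }\Omega,\\
f(\ba Du-\bF)\cdot\bn=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
whose coefficients come from optimal transport. Here $\Omega,\Omega^*\subset\R^n$,
$n\ge2$, are bounded convex domains carrying probability measures $\mu=f\,dx$ and
$\nu=g\,dy$, and $\varphi$ is a Brenier potential from $\mu$ to $\nu$ such that
\begin{equation}\label{ma}
\varphi\in C^2(\Omega),\quad D^2\varphi>0,\quad D\varphi(\Omega)=\Omega^*,
\quad (D\varphi)_\#\mu=\nu.
\end{equation}
The measurable symmetric matrix $\ba$ satisfies, for some $\Lambda\ge1$,
\begin{equation}\label{ell}
\Lambda^{-1}(D^2\varphi)^{-1}\le\ba\le\Lambda(D^2\varphi)^{-1}.
\end{equation}
The densities are positive Borel functions, and we assume that for some $m\ge0$,
\begin{equation}\label{dens}
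\begin{gathered}
f((1-t)x+tz)\ge\Lambda^{-1}t^mf(z)\quad\text{for }x\in\overline\Omega,\ z\in\Omega,\ 0<t\le1,\\
\text{and the same holds for $g$ in $\Omega^*$.}
\end{gathered}
\end{equation}
Densities lying between two positive constants satisfy \eqref{dens} with $m=0$.
More generally, \eqref{dens} holds for every density comparable to the $m$-th power
of a positive concave function, such as $\dist(\cdot,\partial\Omega)^m$.

If $\ba=(D^2\varphi)^{-1}$, then $f\ba=g(D\varphi)\Phi$, where $\Phi$ is the cofactor
matrix of $D^2\varphi$. In this case \eqref{eqn} is the linearization of the second
boundary value problem
\[
g(D\varphi)\det D^2\varphi=f,\qquad D\varphi(\Omega)=\Omega^*.
\]

\subsection{The Linearized Monge-Amp\`ere Operator}
Bounds on the densities do not control the eigenvalues of $D^2\varphi$, so the
theory of uniformly elliptic equations gives no uniform estimates for \eqref{eqn}.
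Caffarelli and Guti\'errez \cite{CG} found that, when $\det D^2\varphi$ lies between
positive constants, the Harnack inequality for $\dv(\Phi Du)=0$ survives if balls
are replaced by compactly contained sections of $\varphi$. Sobolev and Poincar\'e
inequalities on such sections were developed by Tian-Wang \cite{TW} and Maldonado
\cite{M13,M14}. Boundary estimates for the Dirichlet problem were obtained by
Le-Savin \cite{LS} and Le \cite{Le17}, under regularity and quadratic separation
hypotheses at the boundary; see also \cite{Le24}.

The term $\dv(f\bF)$ describes the response of the potential when one marginal
moves with a bounded velocity. Loeper \cite{Lo} studied it in connection with the
time regularity of the polar factorization, and proved interior H\"older estimates
for nearly constant densities. The closeness assumption was removed by Le
\cite{Le18} in the plane, and by Cui, Gu, Le, Wang and Zhou \cite{CGLWZ} in higher
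dimensions.

Optimal transport, however, leads to the Neumann condition in \eqref{eqn}. For the
nonlinear problem, convexity of the domains is enough for $C^{1,\alpha}$ regularity
up to the boundary, by Caffarelli \cite{C92b} and, for degenerate densities,
Jhaveri-Savin \cite{JS}. For the linearized problem, the boundary estimates known
to us rely on smooth data, for which the problem is uniformly elliptic and oblique
\cite{C96,Ur}. To our knowledge, it has been open whether the
Caffarelli-Guti\'errez theory holds up to the boundary for \eqref{eqn}. We show
that it does, with no assumption on the domains other than convexity.

\subsection{The Main Results}
Put $N=n+m$. For $x_0\in\Omega$ and $h>0$, let
\[
S(x_0,h)=\{x\in\Omega:\varphi(x)<\varphi(x_0)+D\varphi(x_0)\cdot(x-x_0)+h\}.
\]
These sections are allowed to reach $\partial\Omega$. Solutions are understood in
the weak sense of Definition \ref{def:weak}, which imposes the Neumann condition
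wherever a section meets $\partial\Omega$.

\begin{theorem}[Harnack inequality up to the boundary]\label{thm:harnack}
Assume \eqref{ma}--\eqref{dens}. Let $x_0\in\Omega$ and $h>0$, and let $u\ge0$ solve
the homogeneous Neumann problem in $S(x_0,2h)$. Then
\[
\sup_{S(x_0,h)}u\le C\inf_{S(x_0,h)}u,\qquad\text{where }C=C(n,m,\Lambda).
\]
\end{theorem}
The proof of Theorem \ref{thm:harnack} is given in Section 5.

The Harnack inequality leads to a global estimate for the inhomogeneous problem.

\begin{theorem}[Global H\"older estimates]\label{thm:holder}
Assume \eqref{ma}--\eqref{dens}. Suppose that $\Omega$ contains a ball of radius
$\rho$, and set $P=\diam(\Omega)\diam(\Omega^*)$. Let $u$ solve \eqref{eqn}, where
\[
M:=\norm{b}_{L^N(\mu)}+\rho^{-1}\norm{\bF}_{L^\infty(\Omega)}<\infty.
\]
Then $u$ has a representative such that, for all $x,x'\in\Omega$,
\begin{equation}\label{holder}
|u(x)-u(x')|\le CMP^{1-\gamma}\big[(x-x')\cdot(D\varphi(x)-D\varphi(x'))\big]^\gamma
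\le CMP\Big(\frac{|x-x'|}{\diam\Omega}\Big)^{\gamma}.
\end{equation}
Moreover,
\begin{equation}\label{energy}
\int_\Omega(D^2\varphi)^{-1}Du\cdot Du\,d\mu\le CM^2P.
\end{equation}
The constants $C>0$ and $\gamma\in(0,1)$ depend only on $n$, $m$ and $\Lambda$.
\end{theorem}
The proof of Theorem \ref{thm:holder} is given in Section 6.

Our last result is about the nonlinear problem. Let $\cC(\Lambda,R)$ be the class of
probability measures whose density lies between $\Lambda^{-1}$ and $\Lambda$ on some
convex domain contained in $B_R(0)$, and vanishes outside that domain. Recall that
$W_\infty(\mu_0,\mu_1)$ is the least $r$ for which some coupling of $\mu_0$ and
$\mu_1$ is concentrated on $\{|x-x'|\le r\}$.

\begin{theorem}[Lipschitz stability of Brenier potentials]\label{thm:stab}
For $i=0,1$, let $\mu_i,\nu_i\in\cC(\Lambda,R)$, let $\Omega_i$ be the domain of
$\mu_i$, and let $\varphi_i$ be a Brenier potential from $\mu_i$ to $\nu_i$. Then
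\[
[\varphi_1-\varphi_0]_{C^\gamma(\Omega_0\cap\Omega_1)}
+\norm{D\varphi_1-D\varphi_0}_{L^1(\Omega_0\cap\Omega_1)}
\le C\big(W_\infty(\mu_0,\mu_1)+W_\infty(\nu_0,\nu_1)\big),
\]
where $\gamma=\gamma(n,\Lambda)\in(0,1)$ and $C=C(n,\Lambda,R)$.
\end{theorem}
The proof of Theorem \ref{thm:stab} is given in Section 7.

\begin{remark}
The linear rate in Theorem \ref{thm:stab} is optimal, as one sees by translating the
target. The theorem also gives time regularity of the polar factorization up to the
boundary. Indeed, let $\mu\in\cC(\Lambda,R)$ have domain $\Omega$, and let
$t\mapsto X_t$ be a Lipschitz curve in $L^\infty(\mu;\R^n)$ with
$(X_t)_\#\mu\in\cC(\Lambda,R)$. Since
$W_\infty((X_t)_\#\mu,(X_s)_\#\mu)\le\norm{X_t-X_s}_{L^\infty}$, the convex
potentials of $X_t$, normalized to have mean zero, form a Lipschitz curve in
$C^\gamma(\overline\Omega)$.
\end{remark}

\begin{remark}
The interior $C^2$ assumption in \eqref{ma} does not enter the constants. It holds
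when $f$ and $g$ are locally H\"older continuous \cite{C92a}, and it is not made in
Theorem \ref{thm:stab}. We do not determine the best exponent $\gamma$.
\end{remark}

\subsection{Related Results on Stability}
For general compactly supported targets, H\"older stability of optimal maps in
integral norms was proved by Delalande-M\'erigot \cite{DM}. The linearized equation
is used to study the stability of potentials by Letrouit-Manole \cite{LM} and by
Gonz\'alez-Sanz, Mordant and Sheng \cite{GMS}. The work closest to Theorem
\ref{thm:stab} is that of Caja-Lopez, Delgadino and Kitagawa \cite{CDK}. They obtain
Lipschitz stability estimates for nondegenerate H\"older continuous densities. Without
continuity, they bound the $L^2$ distance of the potentials by the $L^2$ distance of
the densities. Theorem \ref{thm:stab} gives a pointwise estimate for measurable
densities, in terms of a transport distance, on convex supports that need be neither
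smooth nor fixed.

\subsection{Methods of the proofs}
We first show that the sections are the balls of a quasi-distance up to the
boundary. This part is a variant of the arguments of Caffarelli \cite{C92b} and
Jhaveri-Savin \cite{JS}, combined with the one-dimensional view of the engulfing
property due to Forzani-Maldonado \cite{FM}. We give full proofs in the form needed
here.

The main difficulty in Moser iteration is that the energy density of a cutoff
function has no pointwise bound. We prove that it satisfies a Morrey-type estimate
on all sections, including those at the boundary (Lemma \ref{lem:hess}). This yields
a Sobolev inequality in which that energy density is itself the weight (Proposition
\ref{prop:sob}). The iteration then closes as in the two-weight theory of
Chanillo-Wheeden \cite{CW}. The Poincar\'e inequality is obtained by integration
along segments, as in Rakshit-Wu \cite{RW}. To handle $\bF$, we split off the
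solution with zero boundary values on a section and estimate it by means of
$\Delta\varphi$, as in the interior estimates of Le \cite{Le18} and Kim \cite{Kim}.

Section 2 fixes notation and lists the quoted results. Section 3 treats the geometry
of sections, and Section 4 the Poincar\'e and Sobolev inequalities. The three
theorems are proved in Sections 5, 6 and 7.

\section{Preliminaries}

This section contains the definitions and the known results that we use. Through
Section 6 we assume \eqref{ma}--\eqref{dens}. A constant is called \emph{universal}
if it depends only on $n$, $m$ and $\Lambda$, and $C$, $c$ denote positive universal
constants.

\subsection*{Notation}
For $x,x'\in\Omega$, we write
\begin{itemize}
\item $\delta(x,x')=\varphi(x')-\varphi(x)-D\varphi(x)\cdot(x'-x)$, so that
$S(x,h)=\{\delta(x,\cdot)<h\}$;
\item $d(x,x')=\delta(x,x')+\delta(x',x)=(x-x')\cdot(D\varphi(x)-D\varphi(x'))$;
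\item $\Gamma(u)=(D^2\varphi)^{-1}Du\cdot Du$;
\item $u_E=\fint_Eu\,d\mu=\mu(E)^{-1}\int_Eu\,d\mu$.
\end{itemize}

By \eqref{dens} and a change of variables, if $x\in\overline\Omega$,
$E\subset\Omega$, $0<t\le1$ and $w\ge0$, then
\begin{equation}\label{homothety}
\int_Ew((1-t)x+tz)\,d\mu(z)\le\Lambda t^{-N}\int_{(1-t)x+tE}w\,d\mu.
\end{equation}
The same holds for $\nu$. Condition \eqref{dens} also shows that $f$ and $1/f$ are
locally bounded in $\Omega$.

The hypotheses \eqref{ma} and \eqref{dens} are preserved by affine changes of
variables and by multiplying $\varphi$ by a positive constant. They are also
symmetric under the Legendre transform, which exchanges $(\Omega,\mu,\varphi)$ and
$(\Omega^*,\nu,\varphi^*)$. We mark the objects attached to $\varphi^*$ with a star.
For $y=D\varphi(x)$ and $y'=D\varphi(x')$,
\begin{equation}\label{dual}
\delta^*(y,y')=\delta(x',x),\qquad D^2\varphi^*(y)=(D^2\varphi(x))^{-1}.
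\end{equation}

\begin{definition}[Weak solutions]\label{def:weak}
For an open set $U\subset\Omega$, define the Hilbert spaces
\begin{align*}
\cH(U)&=\Big\{u\in W^{1,2}_{\mathrm{loc}}(U):\int_U(u^2+\Gamma(u))\,d\mu<\infty\Big\},\\
\cH_0(U)&=\{\zeta\in\cH(\Omega):\zeta=0\text{ a.e. in }\Omega\setminus U\}.
\end{align*}
Functions in $\cH_0(U)$ are not required to vanish on $\partial\Omega$. A function
$u\in\cH(U)$ \emph{solves \eqref{eqn} in $U$} if
\begin{equation}\label{weak}
\int_U\ba Du\cdot D\zeta\,d\mu=\int_U(b\zeta+\bF\cdot D\zeta)\,d\mu
\quad\text{for all }\zeta\in\cH_0(U).
\end{equation}
When $U$ is not mentioned, $U=\Omega$. When $b=0$ and $\bF=0$, we say that $u$
\emph{solves the homogeneous Neumann problem in $U$}.
\end{definition}

The equation is uniformly elliptic on compact subsets of $\Omega$. Hence solutions
of the homogeneous problem are continuous in $U$ \cite[Theorem 8.22]{GT}.

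\begin{lemma}[Minkowski and John]\label{lem:john}
If $Z\subset\R^n$ is a bounded open convex set with barycenter $0$, then
$-Z/n\subset Z$, and $B_1\subset TZ\subset B_{n^{3/2}}$ for some linear map $T$.
\end{lemma}

The second assertion follows from the first and John's lemma applied to
$Z\cap(-Z)$. The next result is from \cite{BG}; see \cite[Lemma 2.2.6]{SC} for this
form.

\begin{lemma}[Bombieri-Giusti]\label{lem:bg}
Let $\omega$ be a finite measure, let $(U_t)_{1/2\le t\le1}$ be an increasing family
of measurable sets, and let $w\in L^1(U_1,\omega)$ be positive. Suppose that
\[
\sup_{U_s}w^p\le\frac{C_0}{(t-s)^L\,\omega(U_1)}\int_{U_t}w^p\,d\omega,\qquad
\omega(U_1\cap\{\log w>\lambda\})\le\frac{C_0\,\omega(U_1)}{\lambda}
\]
for all $1/2\le s<t\le1$, $0<p\le1$ and $\lambda>0$. Then $\sup_{U_{1/2}}w$ is
bounded by a constant depending only on $C_0$ and $L$.
\end{lemma}

In Section 7 we use Brenier's theorem \cite{Br} that the convex potential exists and
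has a $\mu$-a.e.\ unique gradient, together with the following two results.

\begin{theorem}[Caffarelli \cite{C96}, Urbas \cite{Ur}]\label{thm:cu}
If $\Omega,\Omega^*$ are smooth and uniformly convex, and $f,g$ are smooth and
positive on their closures, then $\varphi\in C^\infty(\overline\Omega)$ and
$D\varphi:\overline\Omega\to\overline{\Omega^*}$ is a diffeomorphism.
\end{theorem}

\begin{theorem}[Strassen \cite{St}]\label{thm:strassen}
Let $\mu,\mu'$ be compactly supported probability measures on $\R^n$. If
$\mu'(A)\le\mu(\{\dist(\cdot,A)\le r\})$ for every nonempty closed subset $A$ of the
support of $\mu'$, then $W_\infty(\mu,\mu')\le r$.
\end{theorem}

\section{Geometry of Sections}

The goal of this section is Proposition \ref{prop:geom}, which says that $\delta$ is
comparable to $d$ and that the sections have the engulfing and doubling properties.
We derive it from an Aleksandrov-type estimate on centered sections.

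Extend $\varphi$ to $\R^n$ by
\[
\varphi(x)=\sup_{z\in\Omega}\{\varphi(z)+D\varphi(z)\cdot(x-z)\}.
\]
Every subgradient of the extension lies in $\overline{\Omega^*}$. Since $\varphi$ is
strictly convex in $\Omega$, a vector $y\in\Omega^*$ is a subgradient only at the
point $(D\varphi)^{-1}(y)\in\Omega$.

\begin{lemma}[Centered sections]\label{lem:alex}
Let $x_c\in\Omega$ and $h>0$. There is an affine function $\ell$ with
$\ell(x_c)=\varphi(x_c)+h$ such that $Z=\{x\in\R^n:\varphi(x)<\ell(x)\}$ is bounded
and has barycenter $x_c$. Moreover, if $x=x_c+\tau(z-x_c)$ with $z\in\partial Z$ and
$0\le\tau<1$, then
\begin{equation}\label{alex}
\Big(\frac{\ell(x)-\varphi(x)}h\Big)^N\le C(1-\tau).
\end{equation}
\end{lemma}

\begin{proof}
For $p\in\overline{\Omega^*}$, set $\ell_p(x)=\varphi(x_c)+h+p\cdot(x-x_c)$ and
$I(p)=\int_{\R^n}(\ell_p-\varphi)^+dx$. By Fatou's lemma, $I$ is lower
semicontinuous. If $p\in\partial\Omega^*$ and $e$ is an outer normal there, then
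$\ell_p-\varphi$ is nondecreasing in the direction $e$, so $I(p)=\infty$. For $p$ in
a compact subset of $\Omega^*$, the sets $\{\varphi<\ell_p\}$ are uniformly bounded.
Thus $I$ has a minimum point $p\in\Omega^*$, and there
$0=DI(p)=\int_{\{\varphi<\ell_p\}}(x-x_c)\,dx$. We take $\ell=\ell_p$.

To prove \eqref{alex}, we normalize so that $x_c=0$, $h=1$ and
$B_1\subset Z\subset B_{R_0}$, where $R_0=n^{3/2}$. Let $w=\varphi-\ell$. Since
$w(0)=-1$ and $-Z/n\subset Z$, convexity gives $w\ge-(n+1)$ in $Z$. Therefore
$|Dw|\le R_1:=2(n+1)$ in $Z/2$. By \eqref{homothety} and \eqref{ma},
\begin{equation}\label{alex1}
\mu(Z\cap\Omega)\le C\mu\big(\tfrac12(Z\cap\Omega)\big)\le C\nu(B_{R_1}(p)).
\end{equation}

Put $a=-w(x)\in(0,n+1]$ and consider the open convex set
\[
Q=\{q\in\R^n:q\cdot(x'-x)<a\text{ for all }x'\in\overline Z\}.
\]
If $q\in Q$, the function $x'\mapsto w(x')-q\cdot x'$ is smaller at $x$ than on
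$\partial Z$. Hence $p+q$ is a subgradient of $\varphi$ at a point of $Z$. As $Q$ is
open, it follows that $p+Q\subset\Omega^*$, and then that
$p+Q\subset D\varphi(Z\cap\Omega)$.

Let $r=a/(2R_0)$ and let $e$ be an outer unit normal to $Z$ at $z$. The set $Q$
contains $B_r$. Since $e\cdot(x'-x)\le(1-\tau)R_0$ on $\overline Z$, it also contains
$2jre$ for every integer $j$ with $0\le j<1/(1-\tau)$. Consequently $p+Q$ contains
the disjoint balls
\[
\tfrac12(p+2jre)+\tfrac12B_r(p),
\]
and there are at least $1/(1-\tau)$ of them. By \eqref{homothety} for $\nu$, each has
measure at least $c\nu(B_r(p))\ge ca^N\nu(B_{R_1}(p))$. Comparison with
\eqref{alex1} gives \eqref{alex}.
\end{proof}

\begin{proposition}\label{prop:geom}
There is a universal $K\ge2$ such that the following hold with $\theta=9K$ and
$\alpha=1/K$, for all $x_0,x_1\in\Omega$, $h>0$ and $0<s\le1$.
\begin{enumerate}
\item[(i)] $d(x_0,x_1)\le K\delta(x_0,x_1)$.
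\item[(ii)] If $x,x'\in S(x_0,h)$, then $d(x,x')\le8Kh$. In particular,
\[
S(x_0,h)\subset S(x,\theta h)\subset S(x_0,\theta^2h)\quad\text{for }x\in S(x_0,h).
\]
\item[(iii)] $\delta(x_0,x_0+s^{1-\alpha}(x_1-x_0))\le s\,\delta(x_0,x_1)$.
\item[(iv)] $\mu(S(x_0,sh))\ge\Lambda^{-1}s^{(1-\alpha)N}\mu(S(x_0,h))$.
\item[(v)] There is a universal $s_1>0$ such that $S(x,s_1h)\subset S(x_0,2h)$
whenever $x\in S(x_0,h)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $x_1\ne x_0$. Subtracting an affine function, we may assume
$\varphi(x_0)=0$ and $D\varphi(x_0)=0$, so that $\varphi\ge0$ in $\R^n$. For $t\in\R$,
put $x_t=x_0+t(x_1-x_0)$ and $G(t)=\varphi(x_t)$. Then
\[
\delta_1:=G(1)=\delta(x_0,x_1),\qquad d_1:=G'(1)=d(x_0,x_1).
\]
We must bound $\sigma:=3(n+1)\delta_1/d_1$ from below. Let $\eps=1/(2n+1)$ and assume,
as we may, that $\sigma\le\eps$.

Apply Lemma \ref{lem:alex} with center $x_{t_c}$, $t_c=1-\eps$, and height
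$2\delta_1$. Write $l(t)=\ell(x_t)$, so that $2\delta_1\le l(t_c)\le3\delta_1$. The set
$\{G<l\}$ is an interval $(t_c-a_-,t_c+a_+)$, and $1/n\le a_+/a_-\le n$ by Lemma
\ref{lem:john}. Since $l$ is affine and $l(t_c-a_-)\ge0$,
\[
d_1(t_c+a_+-1)\le G(t_c+a_+)=l(t_c+a_+)\le(n+1)l(t_c)\le3(n+1)\delta_1.
\]
Thus $a_+\le\eps+\sigma\le2\eps$, and $a_-\le2n\eps=t_c$. The left endpoint therefore
lies in $[0,1]$, and
\[
l(t_c-a_-)=G(t_c-a_-)\le\delta_1<l(t_c).
\]
So $l$ is increasing and $l(1)-G(1)\ge\delta_1$. In particular $x_1\in Z$. We use
\eqref{alex} at $x_1$, where $\tau=\eps/a_+$, and obtain
$2^{-N}\le C(1-\tau)\le C\sigma/\eps$. This proves (i).

(ii) Let $G(t)=\delta(x_0,x+t(x'-x))$, and let $\bar x$ be the midpoint of $x$ and
$x'$. The convex function $G$ takes values in $[0,h]$ on $[0,1]$, so
$|G'(1/2)|\le2h$. Hence $\delta(\bar x,x)\le2h$ and $\delta(\bar x,x')\le2h$. By (i),
\[
d(x,x')=G'(1)-G'(0)=2d(\bar x,x')+2d(\bar x,x)\le8Kh.
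\]
This gives the first inclusion. The second is the first applied to
$x_0\in S(x,\theta h)$.

(iii) Let $G(t)=\delta(x_0,x_t)$. By (i),
\[
tG'(t)=d(x_0,x_t)=G(t)+\delta(x_t,x_0)\ge G(t)+\alpha\,tG'(t).
\]
Therefore $t^{-1/(1-\alpha)}G(t)$ is nondecreasing on $(0,1]$, which is (iii).

(iv) This follows from (iii) and \eqref{homothety}.

(v) Let $x'\in S(x,sh)$, $y=D\varphi(x)$ and $y_0=D\varphi(x_0)$. For every
$z\in\Omega$,
\begin{equation}\label{three}
\delta(z,x')=\delta(z,x)+\delta(x,x')+(y-D\varphi(z))\cdot(x'-x).
\end{equation}
By convexity of $\Omega^*$, we can choose $z$ with
$D\varphi(z)=y+s^{1-\alpha}(y_0-y)$. Part (iii) for $\varphi^*$ and \eqref{dual} give
$\delta(z,x)\le s\,\delta(x_0,x)<sh$. Thus $z,x'\in S(x,Ksh)$, and by \eqref{three}
and (ii),
\[
s^{1-\alpha}(y-y_0)\cdot(x'-x)\le\delta(z,x')\le8K^2sh.
\]
Using \eqref{three} again, with $x_0$ in place of $z$, we find
$\delta(x_0,x')<(1+s+8K^2s^\alpha)h$. This is less than $2h$ for small $s$.
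\end{proof}

By (ii) and (iv), two intersecting sections of comparable heights have comparable
measures. We will use this without further comment. By (i) and \eqref{dual}, we also
have, for $y=D\varphi(x)$,
\begin{equation}\label{dualsec}
D\varphi(S(x,h))\subset S^*(y,Kh)\subset D\varphi(S(x,K^2h)).
\end{equation}

\section{Poincar\'e and Sobolev Inequalities}

We begin with a Poincar\'e inequality on arbitrary sections. Next, we estimate
averages of $D^2\varphi$ and of its inverse on small sections. Combining the two
gives the weighted Sobolev inequality in Proposition \ref{prop:sob}.

\begin{lemma}[Poincar\'e inequality]\label{lem:poin}
If $S=S(x_0,h)$ and $u\in\cH(S)$, then
\[
\int_S|u-u_S|^2\,d\mu\le Ch\int_S\Gamma(u)\,d\mu.
\]
\end{lemma}

\begin{proof}
For almost every pair $x,z\in S$, the function $u$ is absolutely continuous on the
segment $x_t=(1-t)x+tz$. The Cauchy-Schwarz inequality gives
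\[
|u(z)-u(x)|^2\le\int_0^1D^2\varphi(x_t)(z-x)\cdot(z-x)\,dt\int_0^1\Gamma(u)(x_t)\,dt.
\]
The first factor equals $d(x,z)$, which is at most $8Kh$. We integrate with respect
to $\mu\otimes\mu$. By the symmetry between $x$ and $z$, and by \eqref{homothety},
\begin{align*}
\int_S\int_S|u(z)-u(x)|^2\,d\mu(z)\,d\mu(x)
&\le16Kh\int_{1/2}^1\int_S\int_S\Gamma(u)(x_t)\,d\mu(z)\,d\mu(x)\,dt\\
&\le Ch\,\mu(S)\int_S\Gamma(u)\,d\mu.
\end{align*}
The left-hand side is $2\mu(S)\int_S|u-u_S|^2\,d\mu$.
\end{proof}

\begin{lemma}[Hessian averages]\label{lem:hess}
Let $x\in\Omega$, $h>0$, $z,z'\in S(x,h)$ and $0<s\le1$. Then
\begin{align}
\fint_{S(x,sh)}D^2\varphi\,(z-z')\cdot(z-z')\,d\mu&\le Cs^{2\alpha-1}h,\label{hess1}\\
\fint_{S(x,sh)}\Gamma(\delta(z,\cdot))\,d\mu&\le Cs^{2\alpha-1}h.\label{hess2}
\end{align}
\end{lemma}

\begin{proof}
We first show that, for $z\in S=S(x,h)$,
\begin{equation}\label{radial}
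\int_SD^2\varphi(x')(x'-z)\cdot(x'-z)\,d\mu(x')\le Ch\,\mu(S).
\end{equation}
Fix a unit vector $e$, and let $z+re$, $0\le r<R$, be the part of the ray lying in
$S$. Put $G(r)=\varphi(z+re)$ and $W(r)=r^{n-1}f(z+re)$. Proposition
\ref{prop:geom}(ii) gives $\int_0^RG''\,dr\le8Kh/R$. Let $0<r_0<R$. Applying
\eqref{dens} with each endpoint of the ray as the center of homothety, we obtain
\[
W(r)\ge\Lambda^{-1}2^{1-N}W(r_0)\quad\text{for }\frac{r_0}2\le r\le\frac{r_0+R}2.
\]
This interval has length $R/2$, so $\sup W\le CR^{-1}\int_0^RW\,dr$. Hence
\[
\int_0^Rr^2G''W\,dr\le R^2\cdot\frac{8Kh}R\sup W\le Ch\int_0^RW\,dr.
\]
Integration in $e$ yields \eqref{radial}.

Writing $z-z'=(x'-z')-(x'-z)$, we get \eqref{hess1} for $s=1$. For general $s$, the
points $x+s^{1-\alpha}(z-x)$ and $x+s^{1-\alpha}(z'-x)$ lie in $S(x,sh)$ by
Proposition \ref{prop:geom}(iii). The case already proved, applied in $S(x,sh)$,
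bounds the left-hand side of \eqref{hess1} by $Csh/s^{2-2\alpha}$, as required.

Now write $x'-z=(x'-x)+(x-z)$. Using \eqref{radial} in $S(x,sh)$ for the first term
and \eqref{hess1} for the second, we find
\begin{equation}\label{hess3}
\fint_{S(x,sh)}D^2\varphi(x')(x'-z)\cdot(x'-z)\,d\mu(x')\le Cs^{2\alpha-1}h.
\end{equation}
Finally, if $y'=D\varphi(x')$, then
\[
\Gamma(\delta(z,\cdot))(x')=D^2\varphi^*(y')(y'-D\varphi(z))\cdot(y'-D\varphi(z)).
\]
Therefore \eqref{hess2} follows from \eqref{hess3} for $\varphi^*$, with center
$D\varphi(x)$ and height $Kh$, together with \eqref{dualsec} and doubling.
\end{proof}

To a section $S=S(x_0,h)$, we attach the function, the measure and the larger section
\begin{equation}\label{omega}
\psi=\delta(x_0,\cdot),\qquad
d\omega=\Big(1+\frac{\Gamma(\psi)}h\Big)\chi_S\,d\mu,\qquad
\widehat S=S(x_0,\theta^2h).
\end{equation}
If $x\in S$, then $x_0\in S(x,\theta^2h)$. Thus \eqref{hess2}, with height
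$\theta^2h$, and the inequality $\alpha\le1/2$ give
\begin{equation}\label{morrey}
\omega(S(x,sh))\le Cs^{2\alpha-1}\mu(S(x,sh))\quad\text{for }x\in S,\ 0<s\le\theta^2.
\end{equation}
In particular, $\mu(S)\le\omega(S)\le C\mu(S)$.

\begin{proposition}[Weighted Sobolev inequality]\label{prop:sob}
Let $\kappa=1+\alpha/N$. With the notation \eqref{omega}, every
$u\in\cH(\widehat S)$ satisfies
\begin{equation}\label{sob}
\Big(\frac1{\mu(S)}\int_S|u|^{2\kappa}\,d\omega\Big)^{1/\kappa}
\le\frac C{\mu(S)}\int_{\widehat S}\big(h\Gamma(u)+u^2\big)\,d\mu
\end{equation}
and
\begin{equation}\label{wpoin}
\int_S|u-u_{\widehat S}|^2\,d\omega\le Ch\int_{\widehat S}\Gamma(u)\,d\mu.
\end{equation}
\end{proposition}

\begin{proof}
Normalize $u$ so that $\int_{\widehat S}(h\Gamma(u)+u^2)\,d\mu=\mu(S)$. For $x\in S$
and $0<s\le1$, the section $S(x,sh)$ lies in $\widehat S$. Let
$A_su(x)=u_{S(x,sh)}$. By doubling and Lemma \ref{lem:poin},
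\begin{equation}\label{step}
|A_{s/2}u(x)-A_su(x)|^2\le Csh\fint_{S(x,sh)}\Gamma(u)\,d\mu.
\end{equation}

Fix $x'\in\widehat S$, and let $E=\{x\in S:x'\in S(x,sh)\}$. If $x_1\in E$, then
$E\subset S(x',\theta sh)\subset S(x_1,\theta^2sh)$, and
$\mu(S(x,sh))\ge c\mu(S(x_1,\theta^2sh))$ for all $x\in E$. Hence \eqref{morrey} gives
\[
\int_E\frac{d\omega(x)}{\mu(S(x,sh))}\le Cs^{2\alpha-1}.
\]
We integrate \eqref{step} with respect to $\omega$ and use Fubini's theorem to get
\[
\norm{A_{s/2}u-A_su}_{L^2(\omega)}^2\le Cs^{2\alpha}h\int_{\widehat S}\Gamma(u)\,d\mu
\le Cs^{2\alpha}\mu(S).
\]
By \eqref{ma}, the small sections at a fixed point are comparable to Euclidean balls.
Thus $A_su\to u$ almost everywhere as $s\to0$. Summing over dyadic scales, we obtain
\begin{equation}\label{approx}
\norm{u-A_su}_{L^2(\omega)}^2\le Cs^{2\alpha}\mu(S).
\end{equation}

On the other hand, $\mu(S(x,sh))\ge cs^N\mu(S)$ for $x\in S$, so
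$|A_su|\le C_1s^{-N/2}$ with $C_1$ universal. Given $\lambda\ge C_1$, choose
$s=(C_1/\lambda)^{2/N}$. Then \eqref{approx} yields
\[
\omega(\{|u|>2\lambda\})\le\omega(\{|u-A_su|>\lambda\})
\le C\lambda^{-2-4\alpha/N}\mu(S).
\]
Since $2\kappa<2+4\alpha/N$ and $\omega(S)\le C\mu(S)$, integration in $\lambda$ proves
\eqref{sob}. To get \eqref{wpoin}, apply \eqref{sob} to $u-u_{\widehat S}$, and use
H\"older's inequality and Lemma \ref{lem:poin} in $\widehat S$.
\end{proof}

\section{Harnack Inequality}

In this section, we run Moser iteration with respect to the measure $\omega$. A
logarithmic estimate and Lemma \ref{lem:bg} then give the Harnack inequality on a
smaller section, and a chain argument completes the proof of Theorem
\ref{thm:harnack}.

We keep the notation \eqref{omega} and write $S_t=S(x_0,th)$. For
$1/2\le s<t\le1$, the cutoff function
\[
\eta=\min\Big\{1,\frac{(th-\psi)^+}{(t-s)h}\Big\}
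\]
equals $1$ in $S_s$, vanishes in $\Omega\setminus S_t$, and satisfies
\begin{equation}\label{cutoff}
h\,\Gamma(\eta)\,d\mu\le(t-s)^{-2}\chi_{S_t}\,d\omega.
\end{equation}

\begin{lemma}[Local boundedness]\label{lem:moser}
Let $u$ solve the homogeneous Neumann problem in $\widehat S$. Suppose that either
$p=2$, or $\inf_{\widehat S}u>0$ and $0<|p|\le1$. Then, for $1/2\le s<t\le1$,
\begin{equation}\label{moser}
\sup_{S_s}|u|^p\le\frac C{(t-s)^L\mu(S)}\int_{S_t}|u|^p\,d\omega,
\end{equation}
where $C$ and $L$ are universal. In particular, they do not depend on $p$.
\end{lemma}

\begin{proof}
Let $q\ne0,1$, where $q<2$ is allowed only if $\inf u>0$. Define
\[
H(r)=r\min\{|r|,k\}^{q-2}\quad\text{if }q\ge2,\qquad H(r)=r^{q-1}\quad\text{if }q<2,
\]
where $k>0$. On the range of $u$, the function $H$ is Lipschitz and monotone, and
\[
H(r)^2\le(1+|q-1|^{-1})\,|H'(r)|\,|r|^q.
\]
Proposition \ref{prop:sob} shows that $u\in L^2(\omega)$. By \eqref{cutoff},
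$\eta^2H(u)$ therefore belongs to $\cH_0(\widehat S)$. Using it in \eqref{weak}, we
obtain from \eqref{ell} and the Cauchy-Schwarz inequality that
\[
\int\eta^2|H'(u)|\,\Gamma(u)\,d\mu\le C(1+|q-1|^{-1})\int|u|^q\,\Gamma(\eta)\,d\mu.
\]
If $q\ge2$, we let $k\to\infty$. In all cases, with
$C_q=C(1+q^2)(1+|q-1|^{-2})$, we get
\begin{equation}\label{cacc}
h\int\Gamma\big(\eta|u|^{q/2}\big)\,d\mu\le\frac{C_q}{(t-s)^2}\int_{S_t}|u|^q\,d\omega.
\end{equation}
Put $I(q,t)=\mu(S)^{-1}\int_{S_t}|u|^q\,d\omega$. Whenever this is finite,
\eqref{sob} applies to $\eta|u|^{q/2}$ and gives
\begin{equation}\label{reverse}
I(\kappa q,s)^{1/\kappa}\le CC_q(t-s)^{-2}I(q,t).
\end{equation}

Suppose first that $p=2$, or $-1\le p<0$, or $p=\kappa^{-i-1/2}$ for an integer
$i\ge0$. The exponents $q_j=p\kappa^j$ then stay at a universal distance from $1$, so
$C_{q_j}\le C^{j+1}$. With $t_j=s+2^{-j}(t-s)$, \eqref{reverse} becomes
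\[
I(q_{j+1},t_{j+1})^{\kappa^{-j-1}}
\le\big(C^{j+1}(t-s)^{-2}\big)^{\kappa^{-j}}I(q_j,t_j)^{\kappa^{-j}}.
\]
Iterating, we obtain \eqref{moser} with the exponent $2\kappa/(\kappa-1)$ in place of
$L$.

For a general $p\in(0,1]$, choose $p_0=\kappa^{-i-1/2}$ with $p/\kappa<p_0\le p$.
Raise the estimate for $p_0$ to the power $p/p_0\in[1,\kappa)$, and note that
$I(p_0,t)^{p/p_0}\le CI(p,t)$ by H\"older's inequality. This proves the lemma with
$L=2\kappa^2/(\kappa-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:harnack}]
Adding a constant and letting it tend to zero, we may assume $\inf u>0$.

Suppose first that $u$ is a solution in $S(x_0,2\theta^2h)$. Let
$\zeta=\min\{1,(3-2\psi/(\theta^2h))^+\}$, which equals $1$ in $\widehat S$. We use
$\zeta^2/u$ as a test function. Together with \eqref{hess2}, this gives
\[
\int_{\widehat S}\Gamma(\log u)\,d\mu\le C\int_\Omega\Gamma(\zeta)\,d\mu
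\le\frac C{h^2}\int_{S(x_0,2\theta^2h)}\Gamma(\psi)\,d\mu\le\frac{C\mu(S)}h.
\]
Let $c_0=(\log u)_{\widehat S}$. By \eqref{wpoin} and H\"older's inequality,
\[
\int_S|\log u-c_0|\,d\omega\le C\omega(S).
\]
This estimate and Lemma \ref{lem:moser} show that $e^{-c_0}u$ and $e^{c_0}/u$ satisfy
the hypotheses of Lemma \ref{lem:bg} with $U_t=S_t$. Both are therefore bounded by
$C$ in $S_{1/2}$, and
\begin{equation}\label{small}
\sup_{S(x_0,h/2)}u\le C\inf_{S(x_0,h/2)}u.
\end{equation}

Now let $u$ be a solution only in $S(x_0,2h)$, and let $x\in S(x_0,h)$. Divide the
segment from $x_0$ to $x$ into $k$ equal parts by points $x_0,x_1,\dots,x_k=x$. By
Proposition \ref{prop:geom}(v), $u$ is a solution in each $S(x_j,s_1h)$. By
monotonicity of $D\varphi$ along the segment,
\[
\delta(x_j,x_{j+1})\le d(x_j,x_{j+1})\le d(x_0,x)/k\le Kh/k.
\]
For a large universal $k$, we thus have $x_{j+1}\in S(x_j,s_1h/(4\theta^2))$. Applying
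\eqref{small} at each $x_j$, we conclude that $C^{-1}u(x_0)\le u(x)\le Cu(x_0)$.
\end{proof}

\section{Global H\"older Estimates}

We first turn the Harnack inequality into a decay estimate for the scaled energy
\[
E(u,x,h)=\Big(h\fint_{S(x,h)}\Gamma(u)\,d\mu\Big)^{1/2}.
\]
We then prove Theorem \ref{thm:holder} by comparing $u$, on each section, with a
solution of the homogeneous problem.

\begin{lemma}[Energy decay]\label{lem:decay}
There is a universal $\beta>0$ such that every solution $w$ of the homogeneous
Neumann problem in $S(x,h)$ satisfies
\[
E(w,x,sh)\le Cs^\beta E(w,x,h)\quad\text{for }0<s\le1.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:moser} with $p=2$ to $w-w_{S(x,h)}$, taking
$S=S(x,h/\theta^2)$. Together with \eqref{wpoin}, it gives
\[
\osc_{S(x,h/(2\theta^2))}w\le CE(w,x,h).
\]
For $2h'\le h/(2\theta^2)$, we apply Theorem \ref{thm:harnack} to
$w-\inf_{S(x,2h')}w$ and $\sup_{S(x,2h')}w-w$, and obtain
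$\osc_{S(x,h')}w\le(1-c)\osc_{S(x,2h')}w$. By iteration,
\[
\osc_{S(x,sh)}w\le Cs^\beta E(w,x,h)\quad\text{for }s\le1/(2\theta^2).
\]
For such $s$, \eqref{cacc} with $q=2$, applied to $w-w(x)$ and $S=S(x,sh)$, gives
$E(w,x,sh/2)\le C\osc_{S(x,sh)}w$. This proves the lemma for $s\le1/(4\theta^2)$. For
larger $s$, it follows from doubling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
Let $h_0=\sup_{\Omega\times\Omega}d\le P$. Then $S(x,h_0)=\Omega$ for every
$x\in\Omega$. Fix $x\in\Omega$, and let $h=sh_0$ with $0<s\le1$ and $S=S(x,h)$.

\emph{Step 1: the data.} Differences of points of $\Omega$ include all vectors of
length $\rho$. Hence \eqref{hess1} gives
\begin{equation}\label{lap}
\fint_S\Delta\varphi\,d\mu\le Cs^{2\alpha-1}h_0\rho^{-2}.
\end{equation}
Also $\mu(S)\ge cs^{(1-\alpha)N}$ by Proposition \ref{prop:geom}(iv). Since $N\ge2$,
H\"older's inequality and \eqref{lap} yield
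\begin{equation}\label{data}
h\Big(\fint_Sb^2\,d\mu\Big)^{1/2}
+\Big(h\fint_SD^2\varphi\,\bF\cdot\bF\,d\mu\Big)^{1/2}\le CMh_0s^\alpha.
\end{equation}
Note that $|\bF\cdot D\zeta|^2\le(D^2\varphi\,\bF\cdot\bF)\,\Gamma(\zeta)$. We test
\eqref{weak} with $u-u_\Omega$, and use Lemma \ref{lem:poin} and \eqref{data} with
$s=1$. The result is
\begin{equation}\label{top}
E(u,x,h_0)\le CMh_0,
\end{equation}
which implies \eqref{energy}.

\emph{Step 2: functions vanishing outside $S$.} Let $s\le s_0:=\theta^{-3}$. We claim
that
\begin{equation}\label{fried}
\int_Sv^2\,d\mu\le Ch\int_S\Gamma(v)\,d\mu\quad\text{for }v\in\cH_0(S).
\end{equation}
Since $8K\theta^2h<h_0$, Proposition \ref{prop:geom}(ii) shows that
$S(x,\theta^2h)\ne\Omega$. So there is $z\in\Omega$ with $\delta(x,z)=\theta^2h$. The
sections $S$ and $S(z,h)$ are disjoint. Indeed, a common point $x'$ would give
$x,z\in S(x',\theta h)$, and then $d(x,z)\le8K\theta h<\theta^2h$. Thus $v$ vanishes
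on $S(z,h)$. This section lies in $S(x,2\theta^4h)$ and carries a universal fraction
of its measure. Lemma \ref{lem:poin} in $S(x,2\theta^4h)$ now gives \eqref{fried}.

\emph{Step 3: comparison.} Let $s\le s_0$. By \eqref{data}, \eqref{fried} and the
Lax-Milgram theorem, there is $v\in\cH_0(S)$ solving \eqref{eqn} in $S$. Testing
with $v$ itself gives $E(v,x,h)\le CMh_0s^\alpha$. The difference $w=u-v$ solves the
homogeneous Neumann problem in $S$. For $0<\tau<1$, Lemma \ref{lem:decay} and
doubling give
\begin{align*}
E(u,x,\tau h)&\le E(w,x,\tau h)+E(v,x,\tau h)\\
&\le C_2\tau^\beta E(u,x,h)+C\tau^{-N}Mh_0s^\alpha.
\end{align*}
Set $\gamma=\min\{\alpha,\beta\}/2$, and fix $\tau$ so that
$C_2\tau^\beta\le\tau^\gamma/2$. We iterate along $s=\tau^js_0$, starting from
\eqref{top}, and use doubling for the intermediate heights. This yields
\begin{equation}\label{campanato}
E(u,x,h)\le CMh_0^{1-\gamma}h^\gamma\quad\text{for all }x\in\Omega,\ 0<h\le h_0.
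\end{equation}

\emph{Step 4: conclusion.} By Lemma \ref{lem:poin} and \eqref{campanato},
\[
\fint_{S(x,h)}|u-u_{S(x,h)}|\,d\mu\le CMh_0^{1-\gamma}h^\gamma.
\]
This remains true for $h>h_0$, since then $S(x,h)=\Omega$. Summing over dyadic
heights, we get $|u(x)-u_{S(x,h)}|\le CMh_0^{1-\gamma}h^\gamma$ at every Lebesgue
point $x$ of $u$.

Let $x\ne x'$ be Lebesgue points, and take $h=d(x,x')$. The sections $S(x,h)$ and
$S(x',h)$ lie in $S(x,\theta^2h)$, and all three have comparable measures. Hence the
averages of $u$ over them differ by at most $CMh_0^{1-\gamma}h^\gamma$. Since
$h_0\le P$, the first inequality in \eqref{holder} follows. The second holds because
$d(x,x')\le\diam(\Omega^*)|x-x'|$.
\end{proof}

\section{Stability of Brenier Potentials}

To prove Theorem \ref{thm:stab}, we join two nearby measures by a path with convex
supports and bounded velocity. The derivative of the potential along the path solves
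\eqref{eqn}, so Theorem \ref{thm:holder} applies. An approximation argument then
removes the smoothness of the data.

In this section, $C$ depends only on $n$, $\Lambda$ and $R$. The domain of a measure
in $\cC(\Lambda,R)$ is a convex subset of $B_R$ of volume at least $1/\Lambda$, so it
contains a ball of radius $\rho=\rho(n,\Lambda,R)>0$. We call a measure
\emph{regular} if its domain is smooth and uniformly convex and its density is smooth
and positive up to the boundary.

\begin{lemma}[Connecting paths]\label{lem:path}
There is $\eps_0=\eps_0(n,\Lambda,R)>0$ with the following property. Let
$\mu_0,\mu_1\in\cC(\Lambda,R)$ be regular, with domains $\Omega_0,\Omega_1$ and
$0<\eps:=W_\infty(\mu_0,\mu_1)\le\eps_0$. Then $\mu_0$ is joined to $\mu_1$ by two
consecutive smooth paths of regular measures. Each path $(\sigma_t)_{0\le t\le1}$
lies in $\cC(3\Lambda,R)$, its domains contain $\Omega_0\cap\Omega_1$, and
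\begin{equation}\label{continuity}
\frac d{dt}\int\zeta\,d\sigma_t=\int\bv_t\cdot D\zeta\,d\sigma_t
\quad\text{for all }\zeta\in C^1(\R^n),\qquad\text{where }|\bv_t|\le C\eps.
\end{equation}
\end{lemma}

\begin{proof}
The Hausdorff distance between $\Omega_0$ and $\Omega_1$ is at most $\eps$. If
$\eps_0\le\rho/2$, a comparison of support functions shows that they contain a common
ball of radius $\rho/2$. We take its center as the origin.

\emph{The first path moves the domain.} Let $p_i$ be the Minkowski functional of
$\Omega_i$, and let $p_t=(1-t)p_0+tp_1$. The domains $\Omega_t=\{p_t<1\}$ are smooth
and uniformly convex, and they lie between $\Omega_0\cap\Omega_1$ and
$\Omega_0\cup\Omega_1$. Since $\Omega_i\subset(1+2\eps/\rho)\Omega_{1-i}$, the function
$k_t=(p_0-p_1)/p_t$ satisfies $|k_t|\le C\eps$. Choose a smooth radial function
$0\le\chi\le1$ that vanishes near $0$, equals $1$ outside $B_{\rho/4}$, and has
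$|D\chi|\le C$. Define
\[
\bv_t(x)=\chi(x)k_t(x)\,x.
\]
On $\partial\Omega_t$ we have $\partial_tp_t+\bv_t\cdot Dp_t=0$. Thus the flow
$\Theta_t$ of $\bv_t$ maps $\Omega_0$ onto $\Omega_t$. Since $k_t$ is homogeneous of
degree zero,
\[
|\dv\bv_t|=|k_t|\,|n\chi+x\cdot D\chi|\le C\eps\le1
\]
for small $\eps_0$. Therefore $\sigma_t=(\Theta_t)_\#\mu_0$ has the required
properties. It ends at a regular measure $\mu'$ on $\Omega_1$ with
$W_\infty(\mu',\mu_1)\le C\eps$.

\emph{The second path changes the density.} Let $\sigma_t=(1-t)\mu'+t\mu_1$. For
$\zeta\in C^1(\R^n)$ and $\eps\le1/2$, let $\zeta_\eps(x)$ be the average of
$\zeta((1-\eps)x+\eps z)$ over $z\in B_{\rho/2}$ with respect to Lebesgue measure.
Integration along segments and a change of variables give
\[
\norm{\zeta-\zeta_\eps}_{L^1(\Omega_1)}\le C\eps\norm{D\zeta}_{L^1(\Omega_1)},\qquad
|D\zeta_\eps(x)|\le\frac C{\eps^n}\int_{\Omega_1\cap B_{C\eps}(x)}|D\zeta|
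\quad\text{for }x\in\Omega_1.
\]
Take a coupling of $\mu'$ and $\mu_1$ concentrated on $\{|x-x'|\le C\eps\}$. For such
pairs, the second estimate gives, with a larger $C$,
\[
|\zeta_\eps(x)-\zeta_\eps(x')|\le C\eps^{1-n}\int_{\Omega_1\cap B_{C\eps}(x)}|D\zeta|.
\]
We integrate against the coupling and use the upper bounds on the densities. Together
with the first estimate, this yields
\[
\Big|\int\zeta\,d(\mu_1-\mu')\Big|\le C\eps\norm{D\zeta}_{L^1(\Omega_1)}.
\]
By the Hahn-Banach theorem, there is a vector field $\mathbf J$ with
$|\mathbf J|\le C\eps$ such that
$\int\zeta\,d(\mu_1-\mu')=\int_{\Omega_1}\mathbf J\cdot D\zeta\,dx$ for all $\zeta$.
Dividing $\mathbf J$ by the density of $\sigma_t$, we obtain $\bv_t$ as in
\eqref{continuity}.
\end{proof}

\begin{lemma}[Moving one marginal]\label{lem:one}
Let $\mu_0,\mu_1,\nu\in\cC(\Lambda,R)$ be regular, with domains $\Omega_0$, $\Omega_1$
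and $\Omega^*$, and let $\varphi_i$ be a Brenier potential from $\mu_i$ to $\nu$. Then,
with $\eps=W_\infty(\mu_0,\mu_1)$ and $\gamma=\gamma(n,\Lambda)$,
\begin{align*}
[\varphi_1-\varphi_0]_{C^\gamma(\Omega_0\cap\Omega_1)}
+\norm{D\varphi_1-D\varphi_0}_{L^1(\Omega_0\cap\Omega_1)}&\le C\eps,\\
[\varphi_1^*-\varphi_0^*]_{C^\gamma(\Omega^*)}
+\norm{D\varphi_1^*-D\varphi_0^*}_{L^1(\Omega^*)}&\le C\eps.
\end{align*}
\end{lemma}

\begin{proof}
All the potentials are $R$-Lipschitz, so we may assume $0<\eps\le\eps_0$. Let
$\sigma_t=f_t\,dx$ be one of the paths in Lemma \ref{lem:path}. Write its domain as
$U_t=\{q_t<1\}$, where $q_t=p_t$ for the first path and $q_t=p_1$ for the second. Let
$\phi_t$ be the Brenier potential from $\sigma_t$ to $\nu=g\,dy$, normalized by
$\int\phi_t^*\,d\nu=0$.

We check that $\phi_t$ depends smoothly on $t$. Extend $f_t$ smoothly beyond
$\overline{U_t}$. By Theorem \ref{thm:cu}, the pair $(w,\lambda)=(\phi_t^*,0)$ is a
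smooth solution of
\[
\log\det D^2w+\log f_t(Dw)-\log g=\lambda\ \text{ in }\Omega^*,\quad
q_t(Dw)=1\ \text{ on }\partial\Omega^*,\quad\int w\,d\nu=0.
\]
On $\partial\Omega^*$, the vector $D^2w\,Dq_t(Dw)$ is a positive multiple of the outer
normal. Since $D^2w>0$, the linearized boundary condition is strictly oblique. The
linearization in $(w,\lambda)$ is therefore a Fredholm operator of index zero between
H\"older spaces \cite[Section 6.7]{GT}. It is injective by the strong maximum
principle and Hopf's lemma. The implicit function theorem now gives a smooth family
of uniformly convex solutions for nearby $t$. Their gradients map $\Omega^*$
diffeomorphically onto $U_t$, and equality of the total masses forces $\lambda=0$. By
uniqueness, these solutions are the functions $\phi_t^*$. Hence $\phi_t^*$ and
$\phi_t$ are smooth in $t$ and in space, up to the boundary.

Let $u=\partial_t\phi_t$ and $u^*=\partial_t\phi_t^*$. Differentiating the Legendre
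relation gives
\begin{equation}\label{ustar}
u^*(D\phi_t(x))=-u(x).
\end{equation}
For a smooth function $\xi$, the integral
$\int\xi(D\phi_t)\,d\sigma_t=\int\xi\,d\nu$ is independent of $t$. We differentiate it
using \eqref{continuity}. With $\zeta=\xi\circ D\phi_t$, the result is
\[
\int_{U_t}(D^2\phi_t)^{-1}Du\cdot D\zeta\,d\sigma_t=-\int_{U_t}\bv_t\cdot D\zeta\,d\sigma_t.
\]
Every $\zeta\in C^\infty(\overline{U_t})$ arises in this way, and these functions are
dense in $\cH(U_t)=W^{1,2}(U_t)$. Thus $u$ solves \eqref{eqn} with $b=0$ and
$\bF=-\bv_t$. Condition \eqref{dens} holds with $m=0$ and with $9\Lambda^2$ in place of
$\Lambda$.

The middle expression in \eqref{holder} is symmetric between source and target. So
Theorem \ref{thm:holder} and \eqref{ustar} give
\[
[u]_{C^\gamma(U_t)}+[u^*]_{C^\gamma(\Omega^*)}\le C\eps,\qquad
\int\Gamma(u)\,d\sigma_t=\int\Gamma^*(u^*)\,d\nu\le C\eps^2.
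\]
Moreover, $|Du|^2\le\Delta\phi_t\,\Gamma(u)$, and
$\int\Delta\phi_t\,d\sigma_t\le C$ by \eqref{lap} with $s=1$. The same facts hold for
$u^*$ and $\phi_t^*$. By the Cauchy-Schwarz inequality,
\[
\norm{Du}_{L^1(U_t)}+\norm{Du^*}_{L^1(\Omega^*)}\le C\eps.
\]
Since $U_t\supset\Omega_0\cap\Omega_1$, integration in $t$ along the two paths proves
the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Suppose first that the four measures are regular. The first estimate of Lemma
\ref{lem:one} compares the pairs $(\mu_0,\nu_0)$ and $(\mu_1,\nu_0)$. The second, with
the roles of source and target exchanged, compares $(\mu_1,\nu_0)$ and
$(\mu_1,\nu_1)$. Adding them proves the theorem in this case.

Now let $\mu=f\,dx\in\cC(\Lambda,R)$ be arbitrary, with domain $\Omega$. Choose smooth
uniformly convex domains $\Omega^k\supset\Omega$ converging to $\Omega$ in the
Hausdorff distance. Extend $f$ by $1$, mollify it, restrict it to $\Omega^k$, and
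normalize. For large $k$, this gives regular measures $\mu^k\in\cC(2\Lambda,R+1)$ that
converge to $\mu$ in total variation.

We claim that $W_\infty(\mu^k,\mu)\to0$. Fix $r>0$. Take $k$ so large that the
Hausdorff distance between $\Omega^k$ and $\Omega$ is less than $r/2$, and
\[
\sup_A|\mu^k(A)-\mu(A)|\le\inf_{z\in\Omega}\mu(B_{r/2}(z)).
\]
This is possible because the infimum is positive. Let $A\subset\overline{\Omega^k}$ be
closed and nonempty, and put $A^r=\{\dist(\cdot,A)\le r\}$. If $A^r\supset\Omega$, then
$\mu^k(A)\le1=\mu(A^r)$. Otherwise, since $\Omega$ is connected, there is $z\in\Omega$
with $\dist(z,A)=r/2$. Then $B_{r/2}(z)\subset A^r\setminus A$, and again
$\mu^k(A)\le\mu(A^r)$. Theorem \ref{thm:strassen} proves the claim.

Approximate all four measures in this way, and let $\varphi_i^k$ be the corresponding
potentials, normalized to vanish at a fixed point of $\Omega_i$. They are convex and
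uniformly Lipschitz. Along a subsequence, they converge uniformly on $\Omega_i$, and
their gradients converge almost everywhere. The gradient of the limit pushes $\mu_i$
forward to $\nu_i$, so the limit equals $\varphi_i$ up to a constant. The estimate for
regular measures holds on $\Omega_0\cap\Omega_1$ with constants independent of $k$.
Letting $k\to\infty$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} E. Bombieri and E. Giusti, \emph{Harnack's inequality for elliptic
differential equations on minimal surfaces}, Invent. Math. \textbf{15} (1972), 24--46.

\bibitem{Br} Y. Brenier, \emph{Polar factorization and monotone rearrangement of
vector-valued functions}, Comm. Pure Appl. Math. \textbf{44} (1991), 375--417.

\bibitem{C92a} L. A. Caffarelli, \emph{The regularity of mappings with a convex
potential}, J. Amer. Math. Soc. \textbf{5} (1992), 99--104.

\bibitem{C92b} L. A. Caffarelli, \emph{Boundary regularity of maps with convex
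potentials}, Comm. Pure Appl. Math. \textbf{45} (1992), 1141--1151.

\bibitem{C96} L. A. Caffarelli, \emph{Boundary regularity of maps with convex
potentials II}, Ann. of Math. (2) \textbf{144} (1996), 453--496.

\bibitem{CG} L. A. Caffarelli and C. E. Guti\'errez, \emph{Properties of the solutions
of the linearized Monge-Amp\`ere equation}, Amer. J. Math. \textbf{119} (1997),
423--465.

\bibitem{CDK} F.-U. Caja-Lopez, M. G. Delgadino, and J. Kitagawa, \emph{Stability of
optimal transport maps and second variation of the 2-Monge-Kantorovich distance},
arXiv:2605.24232.

\bibitem{CW} S. Chanillo and R. L. Wheeden, \emph{Harnack's inequality and mean-value
inequalities for solutions of degenerate elliptic equations}, Comm. Partial
Differential Equations \textbf{11} (1986), 1111--1134.

\bibitem{CGLWZ} G. Cui, C. Gu, N. Q. Le, L. Wang, and B. Zhou, \emph{Global H\"older
estimates for linearized Monge-Amp\`ere equations in divergence form with applications
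to dual semigeostrophic equations and periodic homogenization}, arXiv:2610.02071.

\bibitem{DM} A. Delalande and Q. M\'erigot, \emph{Quantitative stability of optimal
transport maps under variations of the target measure}, Duke Math. J. \textbf{172}
(2023), 3321--3357.

\bibitem{FM} L. Forzani and D. Maldonado, \emph{Properties of the solutions to the
Monge-Amp\`ere equation}, Nonlinear Anal. \textbf{57} (2004), 815--829.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential
equations of second order}, Classics in Mathematics, Springer, Berlin, 2001.

\bibitem{GMS} A. Gonz\'alez-Sanz, G. Mordant, and S. Sheng, \emph{Empirical optimal
transport potentials: fast rates and a functional central limit theorem},
arXiv:2608.00649.

\bibitem{JS} Y. Jhaveri and O. Savin, \emph{On the regularity of optimal transports
between degenerate densities}, Arch. Ration. Mech. Anal. \textbf{245} (2022),
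819--861.

\bibitem{Kim} Y. H. Kim, \emph{Interior Harnack inequality and H\"older estimates for
linearized Monge-Amp\`ere equations in divergence form with drift}, arXiv preprint,
2024.

\bibitem{Le17} N. Q. Le, \emph{Boundary Harnack inequality for the linearized
Monge-Amp\`ere equations and applications}, Trans. Amer. Math. Soc. \textbf{369}
(2017), 6583--6611.

\bibitem{Le18} N. Q. Le, \emph{H\"older regularity of the 2D dual semigeostrophic
equations via analysis of linearized Monge-Amp\`ere equations}, Comm. Math. Phys.
\textbf{360} (2018), 271--305.

\bibitem{Le24} N. Q. Le, \emph{Analysis of Monge-Amp\`ere equations}, Graduate Studies
in Mathematics, vol. 240, American Mathematical Society, 2024.

\bibitem{LS} N. Q. Le and O. Savin, \emph{Boundary regularity for solutions to the
linearized Monge-Amp\`ere equations}, Arch. Ration. Mech. Anal. \textbf{210} (2013),
813--836.

\bibitem{LM} C. Letrouit and T. Manole, \emph{Sharp stability of Brenier potentials
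and its link to Poincar\'e inequalities}, arXiv:2610.37659.

\bibitem{Lo} G. Loeper, \emph{On the regularity of the polar factorization for time
dependent maps}, Calc. Var. Partial Differential Equations \textbf{22} (2005),
343--374.

\bibitem{M13} D. Maldonado, \emph{The Monge-Amp\`ere quasi-metric structure admits a
Sobolev inequality}, Math. Res. Lett. \textbf{20} (2013), 527--536.

\bibitem{M14} D. Maldonado, \emph{Harnack's inequality for solutions to the linearized
Monge-Amp\`ere operator with lower-order terms}, J. Differential Equations
\textbf{256} (2014), 1987--2022.

\bibitem{RW} A. Rakshit and D. Wu, \emph{Geometric viewpoint of $L^\infty$ estimates
for linearized Monge-Amp\`ere equations}, arXiv:2610.23848.

\bibitem{SC} L. Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, London
Math. Soc. Lecture Note Series, vol. 289, Cambridge University Press, 2002.

\bibitem{St} V. Strassen, \emph{The existence of probability measures with given
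marginals}, Ann. Math. Statist. \textbf{36} (1965), 423--439.

\bibitem{TW} G.-J. Tian and X.-J. Wang, \emph{A class of Sobolev type inequalities},
Methods Appl. Anal. \textbf{15} (2008), 263--276.

\bibitem{Ur} J. Urbas, \emph{On the second boundary value problem for equations of
Monge-Amp\`ere type}, J. Reine Angew. Math. \textbf{487} (1997), 115--124.

\end{thebibliography}
\end{document}
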